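\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\sm}{\setminus}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mf}{\mathfrak}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Triangular polynomial progressions over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Peluse showed that dense subsets of $\F_q$ contain the expected number of progressions $x,x+P_1(y),\dots,x+P_m(y)$ when $1,P_1,\dots,P_m$ are linearly independent. We determine when the same is true for actions of unipotent groups of any step. In large characteristic, a progression $\Phi_0(x,y),\dots,\Phi_m(x,y)$ in $\F_q^n$ whose terms are triangular in $x$ has the expected count, with a power-saving error, exactly when its terms satisfy no nontrivial identity $\sum_iQ_i(\Phi_i)=0$ of bounded degree. For progressions $x,xg_1(y),\dots,xg_m(y)$ in a unipotent group, this can be read off from the abelianization.
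\end{abstract}

\maketitle

\section{Introduction}

Let $P_1,\dots,P_m\in\Z[y]$ have zero constant term. Bergelson and Leibman~\cite{BL} proved that every set of integers of positive upper density contains a progression
\begin{equation}\label{prog}
x,x+P_1(y),\dots,x+P_m(y)
\end{equation}
with $y\neq0$, and Leibman~\cite{L} extended the underlying recurrence theorem to polynomial sequences in nilpotent groups. Neither result says when a set must contain as many progressions as a random set of the same density.

Over finite fields, such counts are known with power-saving error terms in many commutative cases. Bourgain and Chang~\cite{BC} treated $x,x+y,x+y^2$. Peluse~\cite{P1} and Dong, Li, and Sawin~\cite{DLS} treated any two linearly independent polynomials, and Peluse~\cite{P2} then treated any number of them. Han, Lacey, and Yang~\cite{HLY} and Kuca~\cite{K1,K2} counted progressions with terms $x+P_i(y)v_i$ in $\F_p^n$; see also the recent work of He and Shao~\cite{HS}. In all of these results the terms are translates of $x$.

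Much less is known when the maps involved do not commute. In ergodic theory, the problem of deciding when the count is the expected one is the joint ergodicity problem, surveyed in~\cite{K3}. For nilpotent groups, Bergelson and Leibman~\cite{BL2} solved it for two linear iterates. Koutsogiannis, Kuca, and Sun~\cite{KKS} recently solved it for iterates $T_i^{P_i(y)}$ when the group has step two and the $P_i$ have distinct degrees. They also showed that the general criteria for commuting transformations already fail in step two, and left open what should replace them.

In this paper, we solve the finite field form of this problem, for groups of any step and progressions of any length. Let $x=(x_1,\dots,x_n)$ and $y=(y_1,\dots,y_r)$. We call a polynomial map \emph{triangular} if it has the form
\[
\Phi(x,y)=\big(x_1+c_1(y),\ x_2+c_2(x_1,y),\ \dots,\ x_n+c_n(x_1,\dots,x_{n-1},y)\big).
\]
In Mal'cev coordinates, any polynomial family of elements of a unipotent group acts on a homogeneous space by such a map. A \emph{relation} between triangular maps $\Phi_0,\dots,\Phi_m$ is a tuple of polynomials $Q_0,\dots,Q_m$ in $n$ variables such that
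\begin{equation}\label{rel}
Q_0(\Phi_0(x,y))+\dots+Q_m(\Phi_m(x,y))=0.
\end{equation}
Its degree is the largest degree of the $Q_i$, and it is \emph{nontrivial} if some $Q_i$ is nonconstant.

\begin{theorem}\label{sets}
Let $\Phi_0,\dots,\Phi_m$ be triangular maps with integer coefficients and no nontrivial relation over $\Q$. There exist $C,\gamma>0$, depending only on these maps, such that if the characteristic of $\F_q$ is at least $C$, then any $A\subset\F_q^n$ containing no progression
\[
\Phi_0(x,y),\dots,\Phi_m(x,y)
\]
with distinct terms satisfies $|A|\leq Cq^{n-\gamma}$.
\end{theorem}

This follows from a counting theorem that is uniform in the coefficients. We call a function \emph{$1$-bounded} if it takes values in the closed unit disc.

\begin{theorem}\label{count}
For all $d,m,n,r\in\N$ there exist $C,D,\gamma>0$ such that the following holds. Let $\F_q$ have characteristic at least $C$, and let $\Phi_0,\dots,\Phi_m$ be triangular maps over $\F_q$ of degree at most $d$ with no nontrivial relation of degree at most $D$. Then
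\begin{equation}\label{mix}
\Big|\E_{x\in\F_q^n,\,y\in\F_q^r}\prod_{i=0}^mf_i(\Phi_i(x,y))-\prod_{i=0}^m\E_{z\in\F_q^n}f_i(z)\Big|\leq Cq^{-\gamma}
\end{equation}
for all $1$-bounded $f_0,\dots,f_m:\F_q^n\to\C$.
\end{theorem}

The hypothesis is also necessary. Given a nontrivial relation of degree at most $D$, take $f_i=\psi\circ Q_i$ for a nontrivial additive character $\psi$. The first term in~\eqref{mix} is then $1$, and the second is $O(q^{-1/2})$ by the Weil bound. It is not enough to exclude linear relations. For example, the maps
\[
(x_1,x_2),\qquad(x_1+y,\,x_2+x_1y),\qquad(x_1+y^2,\,x_2+x_1y^3)
\]
have no nontrivial linear relation, but satisfy~\eqref{rel} with $Q_0=z_1^2-z_1-2z_2$, $Q_1=2z_2-z_1^2$, and $Q_2=z_1$.

For progressions in the group itself, however, linear relations in the abelianization are the only obstruction.

\begin{corollary}\label{groups}
For all $d,k,m,r\in\N$ there exist $C,\gamma>0$ such that the following holds when $\F_q$ has characteristic at least $C$. Let $\mf u$ be a Lie algebra of strictly upper triangular $k\times k$ matrices over $\F_q$, let $U=\exp\mf u$, and let $g_1,\dots,g_m:\F_q^r\to U$ have entries that are polynomials of degree at most $d$. Suppose that the coordinates of $\log g_1(y),\dots,\log g_m(y)$ in $\mf u/[\mf u,\mf u]$, together with $1$, are linearly independent. Then, for all $A_0,\dots,A_m\subset U$,
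\begin{multline*}
\#\{(x,y)\in U\times\F_q^r:(x,xg_1(y),\dots,xg_m(y))\in A_0\times\dots\times A_m\}\\
=\frac{|A_0|\cdots|A_m|}{|U|^m}q^r+O_{d,k,m,r}(|U|q^{r-\gamma}).
\end{multline*}
\end{corollary}

When $U=\F_q$ this is Peluse's count~\cite{P2} for~\eqref{prog}. When $U$ is the Heisenberg group, the condition is that the $2m$ superdiagonal entries of the $g_i$ be linearly independent modulo constants, and the corner entries are arbitrary. We know of no earlier power-saving count of this kind with $m\geq2$ in a nonabelian nilpotent group.

The proof of Theorem~\ref{count} also identifies the polynomial phases that can correlate with a progression.

\begin{theorem}\label{phase}
The constants in Theorem~\ref{count} can be chosen so that the following also holds under its hypotheses. Let $\psi$ be a nontrivial additive character, and let $P\in\F_q[x,y]$ have degree at most $d$. Unless $P=\sum_iQ_i\circ\Phi_i$ for some polynomials $Q_i$ of degree at most $D$, we have
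\[
\Big|\E_{x,y}\psi(P(x,y))\prod_{i=0}^mf_i(\Phi_i(x,y))\Big|\leq Cq^{-\gamma}.
\]
\end{theorem}

Such sums are finite field analogues of the oscillatory integrals of Christ, Li, Tao, and Thiele~\cite{CLTT}, and relations play the role of the resonances in Christ's work~\cite{C}. For translations, weights depending only on $y$ were treated by Peluse~\cite{P2} and Hong~\cite{H}. Finally, we can say exactly which triangular progressions are controlled by a Gowers norm.

\begin{theorem}\label{control}
For all $d,m,n,r\in\N$ there exist $C,D,t,\gamma>0$ such that the following holds. Let $\F_q$ have characteristic at least $C$, and let $\Phi_0,\dots,\Phi_m$ be triangular maps of degree at most $d$, no two of which have a nontrivial relation of degree at most $D$. Then, for all $1$-bounded $f_0,\dots,f_m$,
\[
\Big|\E_{x,y}\prod_{i=0}^mf_i(\Phi_i(x,y))\Big|\leq C\min_i\|f_i\|_{U^t(\F_q^n)}^\gamma+Cq^{-\gamma}.
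\]
\end{theorem}

Here too the hypothesis is necessary. If $Q\circ\Phi_i=Q'\circ\Phi_j$ is nonconstant, take $f_i=g\circ Q$ and $f_j=g\circ Q'$ for a random $g:\F_q\to\{\pm1\}$, and let the other functions be $1$.

Our exponents depend on the degrees and are very small. We do not prove the ergodic conjectures of~\cite{KKS}. Nor do we count progressions that do have relations, such as $x,xa^y,xb^{y^2}$ in the Heisenberg group, so our results do not contain those of~\cite{HLY,K1,K2}.

The main difficulty is to obtain a bound in terms of a Gowers norm. The PET induction of Bergelson~\cite{B} and Leibman~\cite{L} gives only box norms whose directions depend on auxiliary parameters. In the commutative setting, these directions are simplified by concatenation~\cite{TZ,K2} and by the smoothing method of Frantzikinakis and Kuca~\cite{FK}. There, translation in any direction is a symmetry of the progression, which is not the case here.

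We instead regard $f_i\circ\Phi_i$ as a function invariant under a subgroup of one fixed nilpotent group. Applying Cauchy-Schwarz along the orbits of a subgroup passes to a fiber product, as in~\cite{P1}, and introduces conjugates of the other subgroups. We work with a class of dual functions that is closed under these operations, in the spirit of Walsh's reducible functions~\cite{W}. Whenever an unwanted direction appears, we absorb it into the invariance group of the dual function. This raises the dimension of that group, so it can happen only boundedly many times. We then finish with the degree-lowering method of Peluse and Prendiville~\cite{P2,PP}, applied in the last coordinate as in~\cite{K1,FK}.

In Section~\ref{s2}, we show that dual functions have large Gowers norms along central directions. This uses three lemmas about subgroups, which are proved in Section~\ref{s3}. We prove Theorems~\ref{count} and~\ref{phase} in Section~\ref{s4}, and the remaining results in Section~\ref{s5}.

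\section{The Cauchy-Schwarz argument}\label{s2}

\subsection{Notation}
Let $p$ be the characteristic of $\F_q$, and fix a nontrivial additive character $\psi$. Implied constants depend only on $d,m,n,r$ and on any other integer parameters in the statement being proved. We take $p$ and $D$ to be sufficiently large in terms of these. Every polynomial that arises has degree $O(1)$, hence less than $p$, and we identify it with the function it defines. For such a polynomial $P$, the Weil bound in one of the variables gives
\begin{equation}\label{weil}
|\E\,\psi(P)|\ll q^{-1/2}\quad\text{if $P$ is nonconstant}.
\end{equation}

Let $0<\delta\leq1/2$. We call a quantity \emph{large} if its absolute value is at least $\delta^{O(1)}$, and we assume that $q\geq\delta^{-C}$ for a sufficiently large $C=O(1)$. Errors that are a fixed negative power of $q$ are then negligible beside large quantities. We often use the fact that a $1$-bounded function with large average is large on a large proportion of its domain.

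When a finite group acts on a finite set $X$, we write
\[
T_gf=f\circ g^{-1},\qquad\Delta_gf=T_gf\cdot\overline f,\qquad\E(f|K)=\E_{k\in K}T_kf
\]
for an element $g$ and a subgroup $K$. With $\|f\|_2^2=\E_X|f|^2$, we have
\begin{equation}\label{proj}
\|\E(f|K)\|_2^2=\E_{k\in K}\E_X\Delta_kf.
\end{equation}
For an abelian subgroup $Z$ and $z\in Z^t$, set $\Delta_z=\Delta_{z_1}\cdots\Delta_{z_t}$ and
\[
\|f\|_{U^t(Z)}^{2^t}=\E_{z\in Z^t}\E_X\Delta_zf.
\]
These are seminorms, they increase with $t$, and $\|f\|_{U^1(Z)}\geq|\E_Xf|$; see~\cite[Chapter 11]{TV}.

Let $\cC$ denote complex conjugation. Given tuples $h^0$ and $h^1$ of length $a$, and $\omega\in\{0,1\}^a$, put $h^\omega=(h_1^{\omega_1},\dots,h_a^{\omega_a})$. If each $b_l$ is $1$-bounded and independent of $h_l$, then $a$ applications of Cauchy-Schwarz give
\begin{equation}\label{box}
\Big|\E_hf(h)\prod_{l=1}^ab_l(h)\Big|^{2^a}\leq\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^a}\cC^{a-|\omega|}f(h^\omega).
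\end{equation}
When $f(h)=g(h_1+\dots+h_a)$, the right side is $\|g\|_{U^a}^{2^a}$.

\subsection{The group $G$ and the averages $\Lambda_P$}
For a polynomial $P$, define
\[
\Lambda_P(f_0,\dots,f_m)=\E_{x,y}\psi(P(x,y))\prod_{i=0}^mf_i(\Phi_i(x,y)),
\]
and write $\Lambda=\Lambda_0$.

Let $X=\F_q^n\times\F_q^r$. Give each $y_j$ weight $1$ and give $x_j$ weight $(d+1)^j$. Let $G$ be the group of all maps
\[
(x,y)\mapsto(x_1+c_1,\dots,x_n+c_n,\,y+b),
\]
where $b\in\F_q^r$ and $c_j$ is a polynomial of smaller weight than $x_j$. It contains the maps $\phi_i(x,y)=(\Phi_i(x,y),y)$. We need the following subgroups:
\begin{itemize}
\item the group $Y$ of translations of $y$;
\item the groups $H_i=\phi_i^{-1}Y\phi_i$, whose orbits are the fibers of the $\Phi_i$;
\item the group $Z_l$ of translations of $x_l$;
\item the normal subgroup $N_l$ of maps that fix $y,x_1,\dots,x_l$.
\end{itemize}
Note that $[Z_l,G]\subset N_l$. In particular, $Z_n$ is central.

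Let $\cP$ be the space of polynomials of weight at most $(d+1)^n$, and let $s=\dim\cP=O(1)$. The operators $T_g$ preserve $\cP$, and $T_g-1$ lowers weights. So we may regard $G$ as a group of unitriangular $s\times s$ matrices. A \emph{Lie subgroup} is a subgroup of $G$ of the form $\exp\mf h$, where $\mf h$ is a Lie algebra of matrices over $\F_q$. Its dimension is $\dim\mf h$. We write $H\vee K$ for the smallest Lie subgroup containing $H$ and $K$.

\begin{lemma}\label{lie}
The groups $G$, $Y$, and $N_l$ are Lie subgroups, as is any conjugate in $G$ of a Lie subgroup. Let $H,K,K'$ be Lie subgroups.
\begin{enumerate}[(i)]
\item If $K$ normalizes $H$, then $HK$ is a Lie subgroup.
\item The inclusion $kK'k^{-1}\subset H$ holds either for all $k\in K$ or for a proportion $O(1/q)$ of them.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{trans}
If $\Phi_i$ and $\Phi_j$ have no nontrivial relation of degree at most $D$, then $H_i\vee H_j$ is transitive on $X$.
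\end{lemma}

The third lemma is a version of PET induction for subgroups. We order $\N_0^s$ lexicographically, which is a well-ordering.

\begin{lemma}\label{pet}
Fix a subgroup $H\subset G$. To each set $\cK$ of subgroups with $H\notin\cK$ one can assign a \emph{type} in $\N_0^s$, with entries at most $|\cK|+1$, so that the following holds. Every nonempty $\cK$ has a member $K$ such that, for every $k\in K$, any set $\cK'\not\ni H$ consisting of members of $(\cK\cup\{H\})\sm\{K\}$ and their conjugates by $k$ has smaller type than $\cK$.
\end{lemma}

\subsection{Bounding dual functions}

\begin{definition}
Let $H$ be a Lie subgroup. A function $F:X\to\C$ is \emph{$(H,M)$-dual} if it is $H$-invariant and is a convex combination of products $b_1\cdots b_M$, where each factor is $1$-bounded and invariant under some Lie subgroup $K$ with $H\vee K$ transitive on $X$.
\end{definition}

The constant $1$ is an admissible factor, so we may always increase $M$. If $b$ is $K$-invariant, then $T_gb$ is $gKg^{-1}$-invariant. If $g$ normalizes $H$, then $H\vee gKg^{-1}=g(H\vee K)g^{-1}$. This gives two closure properties of an $(H,M)$-dual function $F$.
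\begin{enumerate}[(D1)]
\item If $g$ normalizes $H$, then $\Delta_gF$ is $(H,2M)$-dual.
\item If $H'\supset H$ is a Lie subgroup, then $\E(F|H')$ is $(H',M)$-dual.
\end{enumerate}

The basic example comes from $\Lambda$. Define $F_j:\F_q^n\to\C$ by
\begin{equation}\label{dual}
F_j\circ\Phi_j=\E\Big(\prod_{i\neq j}f_i\circ\Phi_i\,\Big|\,H_j\Big),
\end{equation}
so that $\Lambda(f_0,\dots,f_m)=\E_zf_j(z)F_j(z)$. Under the hypotheses of Theorem~\ref{count} or Theorem~\ref{control}, Lemma~\ref{trans} shows that $F_j\circ\Phi_j$ is $(H_j,m)$-dual.

\begin{proposition}\label{key}
Let $M\in\N$. There is $t=O(1)$ such that the following holds. Let $Z$ be an abelian subgroup of $G$, and let $H$ be a Lie subgroup containing $[Z,G]$. If $F$ is $(H,M)$-dual and $\|F\|_2\geq\delta$, then $\|F\|_{U^t(Z)}$ is large.
\end{proposition}

\begin{proof}
Since $[Z,G]\subset H$, the group $Z$ normalizes $H$. Moreover, $[Z,G]$ is normal in $G$, so the action of $G$ on the translates of an $H$-invariant function factors through $G/[Z,G]$. On such functions, therefore, $T_z$ commutes with $T_g$ for all $z\in Z$ and $g\in G$.

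We use downward induction on $\dim H$, proving the result for all $M$ at once. If $H$ is transitive, then $F$ is constant and the result is trivial. So assume that $H$ is not transitive, and that the result holds for all Lie subgroups properly containing $H$.

None of the groups $K$ in the definition of $F$ is contained in $H$. Expanding one copy of $F$ in $\|F\|_2^2$, and multiplying together factors that have the same invariance group, we see that it suffices to prove the following claim.

\smallskip
\noindent\emph{Claim. Let $\cK$ be a set of at most $M$ Lie subgroups, none contained in $H$, and let $b_K$ be $1$-bounded and $K$-invariant for each $K\in\cK$. If $F$ is $(H,M)$-dual and $\E_XF\prod_{K\in\cK}b_K$ is large, then $\|F\|_{U^t(Z)}$ is large for some $t=O(1)$.}
\smallskip

We prove the claim by induction on the type of $\cK$, again for all $M$ at once. Only finitely many types occur for a given $M$, so the constants can be taken to be independent of the type. If $\cK$ is empty, then $\E_XF$ is large and we may take $t=1$.

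Otherwise, choose $K$ as in Lemma~\ref{pet}, and put $B=\prod_{K'\neq K}b_{K'}$. By Cauchy-Schwarz, $\|\E(FB|K)\|_2$ is large. So, by~\eqref{proj},
\begin{equation}\label{step}
\E_X\Delta_kF\cdot\Delta_kB\quad\text{is large}
\end{equation}
for a large proportion of $k\in K$. The function $\Delta_kB$ is a product of functions invariant under the groups $K'$ and $kK'k^{-1}$, for $K'\in\cK\sm\{K\}$. Since $K'\not\subset H$, Lemma~\ref{lie}(ii) lets us discard a proportion $O(1/q)$ of the $k$ and assume that none of these groups lies in $H$.

Suppose first that $K$ does not normalize $H$. By Lemma~\ref{lie}(ii), we can choose $k$ so that also $kHk^{-1}\not\subset H$. We treat $T_kF$ as one more factor, invariant under $kHk^{-1}$. The complex conjugate of~\eqref{step} is then a correlation of $F$ with a family of smaller type having at most $2M$ members, and the claim follows by induction.

Now suppose that $K$ normalizes $H$. By (D1), $\Delta_kF$ is $(H,2M)$-dual, and~\eqref{step} is a correlation of this function with a family of smaller type. Hence there is $t_1=O(1)$ such that $\|\Delta_kF\|_{U^{t_1}(Z)}$ is large for a large proportion of $k$. Interchanging the derivatives and using~\eqref{proj}, we find that
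\[
\E_{k\in K}\|\Delta_kF\|_{U^{t_1}(Z)}^{2^{t_1}}=\E_{z\in Z^{t_1}}\|\E(\Delta_zF|K)\|_2^2
\]
is large.

By Lemma~\ref{lie}(i), $HK$ is a Lie subgroup, and it properly contains $H$. By (D1) and (D2), the function $\E(\Delta_zF|K)=\E(\Delta_zF|HK)$ is $(HK,2^{t_1}M)$-dual. The outer induction hypothesis therefore gives $t_2=O(1)$ such that its $U^{t_2}(Z)$-norm is large for a large proportion of $z$. This function is an average of the functions $T_k\Delta_zF$, all of which have the same $U^{t_2}(Z)$-norm as $\Delta_zF$. By the triangle inequality, $\|\Delta_zF\|_{U^{t_2}(Z)}$ is large for these $z$. Thus $\|F\|_{U^{t_1+t_2}(Z)}$ is large.
\end{proof}

\section{Subgroups of $G$}\label{s3}

\subsection{Preliminaries}
Since $p>2s$, the maps $\exp$ and $\log$ are inverse bijections between the strictly upper triangular and the unitriangular $s\times s$ matrices, and the Baker-Campbell-Hausdorff formula holds~\cite[Chapters 9--10]{Kh}. In particular, the exponential of a Lie algebra of strictly upper triangular matrices is a group. We also use the standard fact that a finite $p$-group acting linearly on a nonzero vector space over $\F_q$ fixes a nonzero vector.

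\begin{proof}[Proof of Lemma~\ref{lie}]
Let $\mf g$ be the Lie algebra of weight-lowering derivations
\[
\sum_jc_j\partial_{x_j}+\sum_jb_j\partial_{y_j},
\]
restricted to $\cP$. By Taylor's formula, $\exp\mf g$ contains the elements of $G$ that change just one coordinate. These generate $G$, and $|\mf g|=|G|$, so $G=\exp\mf g$. The same argument applies to $Y$ and $N_l$. Conjugation commutes with $\exp$, which gives the statement about conjugates.

Write $\mf h,\mf k,\mf k'$ for the Lie algebras of $H,K,K'$. If $K$ normalizes $H$, then $\exp(\tau A)B\exp(-\tau A)\in\mf h$ for all $A\in\mf k$, $B\in\mf h$, and $\tau\in\F_q$. Taking the coefficient of $\tau$ gives $[A,B]\in\mf h$. Thus $\mf h+\mf k$ is a Lie algebra. Its exponential contains $HK$, and both have $|H||K|/|H\cap K|$ elements. This proves (i).

The condition $k\mf k'k^{-1}\subset\mf h$ is a system of polynomial equations of degree at most $2s$ in $\log k\in\mf k$. So (ii) follows from the Schwartz-Zippel lemma.
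\end{proof}

\subsection{Orbits and relations}

\begin{proof}[Proof of Lemma~\ref{trans}]
Let $L=H_i\vee H_j=\exp\mf l$, and suppose that $L$ is not transitive. Fix $v\in X$. Since $\cP$ contains the coordinate functions, an element of $L$ fixes $v$ exactly when it preserves evaluation at $v$ on $\cP$. Hence the stabilizer of $v$ in $L$ is $\exp\mf l_0$, where
\[
\mf l_0=\{A\in\mf l:(AR)(v)=0\text{ for all }R\in\cP\}.
\]

A proper subalgebra of a nilpotent Lie algebra is properly contained in its normalizer. So there is a chain $\mf l_0\subset\dots\subset\mf l_a=\mf l$ in which each term is an ideal of codimension one in the next. Choose $A_e\in\mf l_e\sm\mf l_{e-1}$ for $e=1,\dots,a$. By Lemma~\ref{lie}(i), the orbit $Lv$ is the image of the map
\[
(\tau_1,\dots,\tau_a)\mapsto\exp(\tau_aA_a)\cdots\exp(\tau_1A_1)v,
\]
which is polynomial of degree $O(1)$. The orbit has $q^a$ elements, so $a<n+r$.

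The polynomials on $X$ of degree at most $E$ form a space of dimension $\gg E^{n+r}$, and their compositions with this map lie in a space of dimension $O(E^a)$. Some nonzero polynomial of degree $O(1)$ therefore vanishes on $Lv$. The span of its $L$-translates contains a nonzero $L$-invariant polynomial $R$. This also has degree $O(1)$ and vanishes on $Lv$, so it is nonconstant.

Since $R$ is $H_i$-invariant, we have $R=Q_i\circ\Phi_i$ with $Q_i(z)=R(\phi_i^{-1}(z,0))$. Similarly $R=Q_j\circ\Phi_j$. This is a nontrivial relation of degree $O(1)$, contrary to our hypothesis.
\end{proof}

\subsection{The type of a family}

\begin{proof}[Proof of Lemma~\ref{pet}]
Let $G=G_1\supset G_2\supset\dots\supset G_s=\{1\}$ be the lower central series. For distinct subgroups $A$ and $B$, let $\ell(A,B)$ be the largest $j$ with $AG_j=BG_j$, and set $\ell(A,A)=\infty$. Then
\[
\ell(A,C)\geq\min\{\ell(A,B),\ell(B,C)\},
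\]
with equality when the two terms on the right differ.

Suppose that $\ell(A,K)=j<\infty$ and $k\in K$. Then $k=ga$ with $g\in G_j$ and $a\in A$, so $kAk^{-1}=gAg^{-1}$. Since $g$ is central modulo $G_{j+1}$, we get
\begin{equation}\label{conj}
kAk^{-1}G_{j+1}=AG_{j+1}.
\end{equation}

For a set $\cA$ of subgroups, define $w(\cA;K)\in\N_0^s$ by
\[
w_j(\cA;K)=\#\{AG_{j+1}:A\in\cA,\ \ell(A,K)=j\}.
\]
Call $K\in\cK$ \emph{extreme} if it minimizes $\ell(K,H)$ over $\cK$. The type of a nonempty $\cK$ is the least value of $w(\cK\cup\{H\};K)$ over extreme $K$. It is nonzero. We give the empty set type zero.

Let $K$ attain the type of $\cK$, and let $\cK'$ be nonempty and as in the statement. Put $\cA=\cK\cup\{H\}$ and $\cA'=\cK'\cup\{H\}$, and note that $K\notin\cA'$. By~\eqref{conj}, conjugating $A\neq K$ by $k$ changes neither $j=\ell(A,K)$ nor $AG_{j+1}$. Hence $w(\cA';K)\leq w(\cA;K)$ in every coordinate.

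Let $\ell_0=\ell(K,H)$. As $K$ is extreme, every $A\in\cA$ has $\ell(A,K)\geq\ell_0$. The same is then true of every $A\in\cA'$, and so these also have $\ell(A,H)\geq\ell_0$. Let $j\geq\ell_0$ be the maximum of $\ell(A,K)$ over $A\in\cA'$. There is an extreme member $K^*$ of $\cK'$ with $\ell(K^*,K)=j$. Indeed, if $j>\ell_0$, then any $A$ attaining the maximum has $\ell(A,H)=\ell_0$, so it lies in $\cK'$ and is extreme. If $j=\ell_0$, then every member of $\cK'$ attains the maximum.

For $i<j$, we have $\ell(A,K^*)=i$ if and only if $\ell(A,K)=i$. So $w_i(\cA';K^*)=w_i(\cA';K)$. If $A\in\cA'$ and $\ell(A,K^*)=j$, then $\ell(A,K)=j$ by the maximality of $j$, and $AG_{j+1}\neq K^*G_{j+1}$. Since $K^*G_{j+1}$ is counted by $w_j(\cA';K)$, it follows that $w_j(\cA';K^*)<w_j(\cA';K)$. Thus $w(\cA';K^*)<w(\cA;K)$ in the lexicographic order.
\end{proof}

\section{Proof of Theorems~\ref{count} and~\ref{phase}}\label{s4}

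We prove the two theorems together by induction on $n$, for all $d$ at once. When $n=0$ the $f_i$ are constants. Theorem~\ref{count} is then trivial, and Theorem~\ref{phase} is~\eqref{weil}.

Let $n\geq1$. Write points of $\F_q^n$ as $z=(z',u)$ with $u\in\F_q$, and write
\[
\Phi_i(x,y)=\big(\Phi_i'(x',y),\ x_n+c_i(x',y)\big).
\]
A relation between the $\Phi_i'$ is also a relation between the $\Phi_i$. So both theorems hold for the corresponding averages $\Lambda'_P$.

In this section $Z=Z_n$, and $\Delta_hf(z',u)=f(z',u+h)\overline{f(z',u)}$ for $h\in\F_q$. Each $\Phi_i$ commutes with translations of the last coordinate. In particular, $f$ and $f\circ\Phi_i$ have the same $U^t(Z)$-norm. A \emph{vertical character} is a function of the form
\[
f(z',u)=\alpha(z')\psi(\xi(z')u),
\]
where $\alpha$ is $1$-bounded and $\xi:\F_q^{n-1}\to\F_q$ is arbitrary.

\begin{lemma}\label{vertical}
The estimate~\eqref{mix} holds when every $f_i$ is a vertical character.
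\end{lemma}

\begin{proof}
Let $\ve\ll q^{-\gamma}$ bound the errors in both theorems in dimension $n-1$, and put $\eta=\ve^{1/(m+2)}$. Averaging over $x_n$ gives
\[
\Lambda(f_0,\dots,f_m)=\E_{x',y}1_{\sum_i\xi_i(\Phi_i')=0}\ \psi\Big(\sum_i\xi_i(\Phi_i')c_i\Big)\prod_i\alpha_i(\Phi_i').
\]
Call $\tau\in\F_q$ \emph{popular} for $\xi_i$ if $\tau=0$ or if $\xi_i=\tau$ on a set of density at least $\eta$. Let $E_i$ be the set on which $\xi_i$ takes unpopular values.

The proportion of $(x',y)$ for which $\sum_l\xi_l(\Phi_l')=0$ and $\Phi_i'\in E_i$ equals
\[
\E_u\Lambda'\big(\psi(u\xi_0),\dots,1_{E_i}\psi(u\xi_i),\dots,\psi(u\xi_m)\big).
\]
By Theorem~\ref{count} in dimension $n-1$, this is at most
\[
\E_u|\E_{z'}1_{E_i}(z')\psi(u\xi_i(z'))|+\ve\leq\eta^{1/2}+\ve.
\]
The last inequality follows from Cauchy-Schwarz and orthogonality.

The remaining $(x',y)$ contribute a sum of $O(\eta^{-m-1})$ terms
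\[
\Lambda'_{\sum_i\tau_ic_i}(\alpha_01_{\xi_0=\tau_0},\dots,\alpha_m1_{\xi_m=\tau_m}),
\]
indexed by tuples of popular values with $\sum_i\tau_i=0$. If $\sum_i\tau_ic_i=\sum_iQ_i\circ\Phi_i'$ with the $Q_i$ of degree $O(1)$, then the polynomials $\tau_iu-Q_i(z')$ form a relation between the $\Phi_i$. This forces every $\tau_i$ to vanish. So, by Theorem~\ref{phase} in dimension $n-1$, each term with $(\tau_i)\neq0$ is at most $\ve$ in absolute value. The term with $(\tau_i)=0$ is $\prod_i\E f_i+O(\ve)$. The total error is $O(\eta^{1/2})$.
\end{proof}

We now remove the restriction on the functions, one at a time.

\begin{lemma}\label{lower}
Let $0\leq j\leq m$. Suppose that~\eqref{mix} holds whenever $f_i$ is a vertical character for all $i\geq j$. Then it holds, with new constants, whenever $f_i$ is a vertical character for all $i>j$.
\end{lemma}

\begin{proof}
Each $f_i$ is a constant plus a function of mean zero. For a vertical character we use instead the decomposition
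\[
f_i=\E f_i+f_i1_{\xi_i\neq0}+(f_i1_{\xi_i=0}-\E f_i),
\]
whose last two terms are bounded multiples of vertical characters of mean zero. By multilinearity, we may assume that each $f_i$ with $i\neq j$ is constant or has mean zero. If they are all constant, then the left side of~\eqref{mix} vanishes. So assume that one of them has mean zero and that $|\Lambda(f_0,\dots,f_m)|\geq\delta$. We will reach a contradiction from our standing assumption $q\geq\delta^{-C}$, which proves the lemma on taking $\delta=q^{-1/C}$.

Let $F=F_j$ be as in~\eqref{dual}. Then $\|F\|_2\geq\delta$. By Proposition~\ref{key}, $\|F\|_{U^{a+2}(Z)}$ is large for some $0\leq a\ll1$. We show that if $a\geq1$, then $\|F\|_{U^{a+1}(Z)}$ is large as well.

A $1$-bounded function on $\F_q$ with large $U^2$-norm has a large Fourier coefficient. So there are a set $S\subset\F_q^{n-1}\times\F_q^a$ of large density and a function $\theta:\F_q^{n-1}\times\F_q^a\to\F_q$ such that
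\begin{equation}\label{coef}
\E_u\Delta_hF(z',u)\psi(\theta(z',h)u)\quad\text{is large for all }(z',h)\in S.
\end{equation}
Hence there is a $1$-bounded $\beta$, supported on $S$, such that
\begin{equation}\label{corr}
\E_{z',h,u}\Delta_hF(z',u)\beta(z',h)\psi(\theta(z',h)u)\quad\text{is large}.
\end{equation}

Write $F=\E_yB_y$, where $B_y(z)=\prod_{i\neq j}f_i(\Phi_i(\phi_j^{-1}(z,y)))$. One factor of $\Delta_hF(z',u)$ is $F(z',u+h_1+\dots+h_a)$, and each of the others is independent of some $h_l$. Expand the first factor as an average over $y$, apply~\eqref{box} for each fixed $(z',u,y)$, and use H\"older's inequality. After translating $u$ by $h_1^0+\dots+h_a^0$, we find that
\[
\E_{h^0,h^1}\Lambda(g_0,\dots,g_m)\quad\text{is large}.
\]
Here $g_i=\Delta_{h^1-h^0}f_i$ for $i\neq j$, and
\[
g_j(z',u)=\widetilde\beta(z')\psi(\widetilde\theta(z')u),\qquad\widetilde\theta(z')=\sum_{\omega\in\{0,1\}^a}(-1)^{a-|\omega|}\theta(z',h^\omega).
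\]
The function $\widetilde\beta$ depends on $h^0$ and $h^1$, is $1$-bounded, and vanishes unless $(z',h^0)\in S$.

Derivatives of vertical characters are vertical characters, so our hypothesis applies to $g_0,\dots,g_m$. It shows that $\E_{h^0,h^1}|\E g_j|$ is large. Thus, for a large proportion of $(z',h^0,h^1)$, we have both $(z',h^0)\in S$ and $\widetilde\theta(z')=0$. Fix a value of $h^1$ for which this remains true. On a subset of $S$ of large density, we then have
\[
\theta(z',h)=\theta_1(z',h)+\dots+\theta_a(z',h),
\]
where $\theta_l$ is independent of $h_l$. By~\eqref{coef} and positivity,
\[
\E_{z',h}\Big|\E_u\Delta_hF(z',u)\psi\Big(u\sum_l\theta_l\Big)\Big|^2=\E_{z',u,h,v}\Delta_v\Delta_hF(z',u)\prod_l\psi(v\theta_l(z',h))
\]
is large. Every factor on the right other than $F(z',u+h_1+\dots+h_a+v)$ is independent of one of $h_1,\dots,h_a,v$. So~\eqref{box} shows that $\|F\|_{U^{a+1}(Z)}$ is large.

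After $O(1)$ iterations we reach $a=0$. Now~\eqref{corr} says that $\E_zFg$ is large for some vertical character $g$. That is, $\Lambda(f_0,\dots,f_m)$ remains large when $f_j$ is replaced by $g$. This contradicts our hypothesis, since one of the other functions has mean zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
Start from Lemma~\ref{vertical}, and apply Lemma~\ref{lower} for $j=0,\dots,m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{phase}]
Suppose that $\Lambda_P(f_0,\dots,f_m)$ is large. We must write $P=\sum_iQ_i\circ\Phi_i$ with the $Q_i$ of degree $O(1)$. Put $P_h(x,y)=P(x',x_n+h,y)-P(x,y)$. By Cauchy-Schwarz in $(x',y)$,
\begin{equation}\label{vdc}
|\Lambda_P(f_0,\dots,f_m)|^2\leq\E_h\Lambda_{P_h}(\Delta_hf_0,\dots,\Delta_hf_m).
\end{equation}

Suppose first that $P$ does not involve $x_n$, so that $P_h=0$. Fix $j$, and define $F$ as in~\eqref{dual} with the extra factor $\psi(P)$, so that $\Lambda_P(f_0,\dots,f_m)=\E_zf_jF$. Then $\Lambda_P$ remains large when $f_j$ is replaced by $\overline F$. By~\eqref{vdc} and Theorem~\ref{count}, $\E_h|\E_z\Delta_hF|$ is large. Let
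\[
\widehat F(z',\tau)=\E_uF(z',u)\psi(-\tau u),\qquad\mu(\tau)=\E_{z'}|\widehat F(z',\tau)|^2.
\]
Parseval's identity gives $\sum_\tau\mu(\tau)\leq1$ and $\sum_\tau\mu(\tau)^2=\E_h|\E_z\Delta_hF|^2$. So some $\mu(\tau)$ is large. This is the value of $\Lambda_P$ when $f_j$ is replaced by $\overline{\widehat F(z',\tau)}\psi(-\tau u)$.

Doing this for each $j$ in turn, we may assume that $f_i(z',u)=\alpha_i(z')\psi(\tau_iu)$ for constants $\tau_i$. Then $\sum_i\tau_i=0$, and $\Lambda'_{P+\sum_i\tau_ic_i}(\alpha_0,\dots,\alpha_m)$ is large. Theorem~\ref{phase} in dimension $n-1$ gives $P+\sum_i\tau_ic_i=\sum_iQ_i\circ\Phi_i'$. Hence
\[
P=\sum_i(Q_i(z')-\tau_iu)\circ\Phi_i,
\]
as required.

In general, we induct on the degree $e$ of $P$ in $x_n$. Let $e\geq1$. By~\eqref{vdc} and induction, there is $D'=O(1)$ such that, for a large proportion of $h$, the polynomial $P_h$ lies in the vector space $W$ of sums $\sum_iQ_i\circ\Phi_i$ with $\deg Q_i\leq D'$. The map $h\mapsto P_h+W$ is a polynomial of degree at most $e$ with more than $e$ zeros, so all its coefficients vanish. The coefficient of $h$ gives
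\[
\partial P/\partial x_n=\sum_iQ_i\circ\Phi_i
\]
for some $Q_i$ of degree at most $D'$. Let $R_i$ be an antiderivative of $Q_i$ in the last variable. Then $P'=P-\sum_iR_i\circ\Phi_i$ has degree $O(1)$ and does not involve $x_n$, and
\[
\Lambda_P(f_0,\dots,f_m)=\Lambda_{P'}(f_0\psi(R_0),\dots,f_m\psi(R_m)).
\]
The first case, with a larger value of $d$, now applies to $P'$.
\end{proof}

\section{Proofs of the remaining results}\label{s5}

\subsection{Counting in sets and in groups}

\begin{proof}[Proof of Theorem~\ref{sets}]
The absence of nontrivial relations of degree at most $D$ is a rank condition on an integer matrix. It therefore persists over $\F_q$ once $p$ is large enough. In particular, the $\Phi_i$ are distinct over $\F_q$, so only a proportion $O(1/q)$ of the pairs $(x,y)$ give a progression with a repeated term. If $A$ has density $\alpha$ and contains no other progressions, then Theorem~\ref{count} gives $\alpha^{m+1}\ll q^{-\gamma}+q^{-1}$.
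\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
Set $g_0=1$. Identify $U$ with $\mf u$ by the logarithm, and choose a basis of $\mf u$ adapted to its lower central series. By the Baker-Campbell-Hausdorff formula, the maps $\Phi_i(x,y)=xg_i(y)$ are triangular of degree $O(1)$. By Theorem~\ref{count}, it suffices to rule out a nontrivial relation of degree $O(1)$.

Suppose that there is one. Its left translates are also relations of degree $O(1)$, and the $p$-group $U$ acts on their span modulo trivial relations. A nonzero fixed vector gives a nontrivial relation $(Q_i)$ such that $Q_i(gx)-Q_i(x)$ is independent of $x$ for every $g\in U$. Then $\chi_i=Q_i-Q_i(1)$ is a homomorphism from $U$ to $\F_q$.

The polynomial $\lambda_i=\chi_i\circ\exp$ has degree less than $p$ and satisfies $\lambda_i(\tau A)=\tau\lambda_i(A)$ for $\tau\in\F_p$, so it is linear. Comparing coefficients of $\tau^2$ in
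\[
\chi_i(\exp(\tau A)\exp(\tau B))=\tau\lambda_i(A+B)
\]
shows that $\lambda_i$ vanishes on $[\mf u,\mf u]$. The relation now says that $\sum_{i\geq0}\lambda_i=0$ and that $\sum_{i\geq1}\lambda_i(\log g_i(y))$ is constant. Our hypothesis forces every $\lambda_i$ to vanish, which is a contradiction.
\end{proof}

\subsection{Gowers norms on $\F_q^n$}
Let $V=Z_1\cdots Z_n$ be the group of all translations of $x$. The $YN_l$-invariant functions are those that depend only on $x_1,\dots,x_l$.

\begin{lemma}\label{full}
Let $0\leq l\leq n$ and $M\in\N$. There is $t=O(1)$ such that, if $F$ is $(YN_l,M)$-dual and $\|F\|_2$ is large, then $\|F\|_{U^t(V)}$ is large.
\end{lemma}

\begin{proof}
We induct on $l$. When $l=0$, the function $F$ is constant. For $l\geq1$, set
\[
I(a,b)=\E_{z\in Z_l^a,\,v\in V^b}\E_X\Delta_z\Delta_vF.
\]
Since $[Z_l,G]\subset N_l$, Proposition~\ref{key} shows that $I(a,0)$ is large for some $a=O(1)$.

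Suppose that $I(a,b)$ is large, where $a\geq1$ and $a,b=O(1)$. By~\eqref{proj},
\[
I(a,b)=\E_{z\in Z_l^{a-1},\,v\in V^b}\|\E(\Delta_z\Delta_vF|Z_l)\|_2^2.
\]
As $V$ normalizes $YN_l$, the function $\E(\Delta_z\Delta_vF|Z_l)=\E(\Delta_z\Delta_vF|YN_{l-1})$ is $(YN_{l-1},O(1))$-dual. By induction, there is $t'=O(1)$ such that its $U^{t'}(V)$-norm is large for a large proportion of $(z,v)$. By the triangle inequality, the same holds for $\Delta_z\Delta_vF$. Thus $I(a-1,b+t')$ is large. Repeating this until $a=0$ proves the lemma.
\end{proof}

To pass from dual functions to arbitrary ones, we use the next lemma. For balanced functions of sets it is due to Castro-Silva~\cite{CS}, and we include a proof for general functions. Call a function on $V^N$ \emph{$t$-simple} if it is a product of $1$-bounded functions, each depending on fewer than $t$ of the $N$ variables.

\begin{lemma}\label{simple}
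Let $t,N\in\N$, and let $g:V\to\C$ be $1$-bounded with $\|g\|_{U^t}$ large. Then $\E_{v\in V^N}g(v_1+\dots+v_N)B(v)$ is large for some $t$-simple $B$.
\end{lemma}

\begin{proof}
We induct on $t$ and then on $N$. If $t=1$, take $B=1$. If $N<t$, take $B=\overline g(v_1+\dots+v_N)$. So let $N\geq t\geq2$, and put $\sigma=v_1+\dots+v_{N-1}$.

For a large proportion of $v_N$, the function $\sigma\mapsto g(\sigma+v_N)\overline{g(\sigma)}$ has large $U^{t-1}$-norm. Applying the induction hypothesis for each such $v_N$, we find that $\E_vg(\sigma+v_N)\overline{g(\sigma)}B(v)$ is large for a function $B$ that is $(t-1)$-simple in $v_1,\dots,v_{N-1}$ for each fixed $v_N$. In particular, $B$ is $t$-simple. Let $g'(\sigma)$ be the conditional expectation of $g(\sigma+v_N)B(v)$ given $\sigma$. Then
\[
\|g'\|_2^2=\E_vg(\sigma+v_N)\overline{g'(\sigma)}B(v)
\]
is large.

The substitution $(v_1,v_N)\mapsto(v_1+h,v_N-h)$ fixes $\sigma+v_N$. Cauchy-Schwarz in this direction shows that
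\[
\E_{h,v}\overline{g'(\sigma+h)}g'(\sigma)B_h(v)
\]
is large, where $B_h$ is again $(t-1)$-simple in $v_1,\dots,v_{N-1}$ for fixed $v_N$. Applying~\eqref{box} in $v_1,\dots,v_{t-1}$ and averaging over $h$, we see that $\|g'\|_{U^t}$ is large.

By induction on $N$, the function $g'(v_1'+\dots+v_{N-1}')$ has large correlation with a $t$-simple function $B'(v')$. Expand $g'$, and write $v_i'=v_i+h_i$ with $h_1+\dots+h_{N-1}=0$. For some fixed choice of the $h_i$, the $t$-simple function $B(v)B'(v_1+h_1,\dots,v_{N-1}+h_{N-1})$ has large correlation with $g(v_1+\dots+v_N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{control}]
By symmetry, it suffices to show that if $\Lambda(f_0,\dots,f_m)$ is large, then so is a Gowers norm of $f_0$ of degree $O(1)$. After composing with $\phi_0^{-1}$ and increasing $d$, we may assume that $\Phi_0(x,y)=x$.

Conjugation by $\phi_j$ carries $H_j$ to $Y$, so $(x,y)\mapsto F_j(x)$ is $(Y,m)$-dual. By Lemma~\ref{full} with $l=n$, there is $t=O(1)$ such that $\|F_j\|_{U^t}$ is large whenever $\Lambda(f_0,\dots,f_m)$ is large.

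Put $L=(t-1)d+1$, and let $\mathcal S$ be the collection of subsets of $\{1,\dots,L\}$ of size at most $d$. Apply Lemma~\ref{simple} to $F_j$ with variables $v_A$ indexed by $A\in\mathcal S$. It shows that $\Lambda$ remains large when $f_j$ is replaced by a function
\[
g_j(z)=\E_{v:\,\sum_Av_A=z}B_j(v)
\]
with $B_j$ $t$-simple. Do this for $j=1,\dots,m$ in turn, and then fix $y$ so that $\E_xf_0(x)\prod_{j\geq1}g_j(\Phi_j(x,y))$ is large.

Substitute $x=w_1+\dots+w_L$ with $w_1,\dots,w_L\in\F_q^n$. Since $\Phi_j$ has degree at most $d$, we can write
\[
\Phi_j(x,y)=\sum_{A\in\mathcal S}\Psi_{j,A},
\]
where $\Psi_{j,A}$ depends only on the $w_l$ with $l\in A$. Therefore
\[
g_j(\Phi_j(x,y))=\E_{v:\,\sum_Av_A=0}B_j\big((v_A+\Psi_{j,A})_{A\in\mathcal S}\big).
\]
For fixed $v$, each factor of $B_j$ on the right depends on at most $(t-1)d<L$ of the $w_l$. So $f_0(w_1+\dots+w_L)$ has large correlation with a product of $1$-bounded functions, each of which omits a variable. By~\eqref{box}, $\|f_0\|_{U^L(\F_q^n)}$ is large.
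\end{proof}

\end{document}
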